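\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\rest}{\mathord{\restriction}}
\newcommand{\cat}{{}^\frown}

\title{$AD$ and co-countable uniformization imply that all sets of reals are $\Theta$ universally Baire}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

This note determines when, in a model of $ZF+AD$, all sets of reals are $\Theta$ universally Baire. We write $\bR=\omega^\omega$. A set $A\subseteq\bR$ is \emph{$\Theta$ universally Baire} ($\Theta$-uB) if there are trees $T,S$ on $\omega\times Ord$ such that $A=p[T]$, and $p[T]=\bR\setminus p[S]$ holds in every generic extension by a poset that is a surjective image of $\bR$. \emph{Co-countable uniformization} says that for every family $(Y_x:x\in\bR)$ of countable sets of reals there is $F:\bR\to\bR$ with $F(x)\notin Y_x$ for all $x$.

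\begin{theorem}\label{main} Assume $ZF+AD$. The following are equivalent.
\begin{enumerate}
\item Co-countable uniformization.
\item $DC_\bR$ holds, every set of reals is $\infty$-Borel, and for every $A\subseteq\bR$ some set of reals is not ordinal definable from $A$ and a real.
\item Every set of reals is Suslin.
\item $AD_\bR$.
\item Every set of reals is $\Theta$-uB.
\end{enumerate}
\end{theorem}

Sargsyan \cite{Sar} proved that 4 implies 5, taking as known that $AD_\bR$ makes all sets Suslin. Theorem \ref{main} weakens his hypothesis to clause 1, which is also necessary. It does not assume $DC$, and so it gives that \emph{$AD_\bR$ implies $AD^+$} (Corollary \ref{adplus}). The class of posets cannot be enlarged to include $Coll(\omega,\Theta)$ (Proposition \ref{sharp}).

The closest earlier result is due to Woodin, building on Becker \cite{Becker} and Harrington--Kechris \cite{HK}: under $AD+DC$, full uniformization implies that all sets are Suslin (see \cite{Larson}). This is often quoted without $DC$. However, the proof needs a proper initial segment of the Wadge hierarchy that is closed under uniformization. One gets it by closing off in $\omega$ steps, which is not possible if $\cf(\Theta)=\omega$, and $AD_\bR$ does not exclude that case \cite{Solovay}. Thus \cite{DIMT} records that $AD_\bR+DC$ implies $AD^+$, and \cite{AMR} records that $AD_\bR$ is equivalent to $AD$ plus uniformization over $ZF+DC$. To our knowledge both statements have been open over $ZF$. We avoid closure points by proving a local theorem.

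\begin{theorem}\label{local} Assume $ZF+AD+DC_\bR$ and that every set of reals is $\infty$-Borel. Let $A\subseteq \bR$, and suppose that some set of reals is not ordinal definable from $A$ and a real. Then $A$ is Suslin. If there is a normal fine measure on $\wp_{\omega_1}(\bR)$, then $A$ is $\Theta$-uB.
\end{theorem}

Woodin proved the Suslin conclusion from $AD^+$ (see \cite{Larson}). The new point is that ordinal determinacy is not needed. As far as we know, Theorem \ref{local} and the sufficiency of clause 1 are new even under $DC$. We do not know whether the $\infty$-Borel hypothesis can be dropped from Theorem \ref{local}, and we do not settle whether $AD$ implies $AD^+$.

Several ingredients are borrowed. The results on $\infty$-Borel codes are Woodin's, and we prove them so that the reader can see where $DC$ is used. The plan of Section \ref{trees} is adapted from \cite{Becker} and \cite{HK}. That Suslin sets give $AD_\bR$ is a theorem of Martin and Woodin, which we quote. Obtaining universally Baire representations from ultrapowers of trees is a known method (see the introduction of \cite{LSW}).

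\section{$\infty$-Borel codes}\label{codes}

We assume $ZF+AD$ throughout. We identify pairs of reals with reals using the join $\oplus$. If $d$ is a Turing degree, $\sigma_d$ is the set of reals recursive in $d$. \emph{Cofinal} and \emph{cone} refer to $\leq_T$ when applied to reals or degrees. We fix a coding $t\mapsto f_t$ of all Lipschitz functions such that $(t,y)\mapsto f_t(y)$ is recursive. $OD_a$ means ordinal definable from the single parameter $a$, and $\HOD_a$ is the associated model of $ZFC$.

We use the following standard consequences of $AD$ (see \cite{Jackson,Larson}).
\begin{enumerate}
\item Countable choice for reals, the Baire and perfect set properties, and Turing determinacy. Every wellorderable set of reals is countable.
\item (Wadge) For $P,Q\subseteq\bR$, either $P$ is Lipschitz reducible to $Q$ or $\bR\setminus Q$ is Lipschitz reducible to $P$. Under $DC_\bR$ each $P$ has a Wadge rank $w(P)<\Theta$, shared with its complement. A selfdual set that is not clopen is a countable union of sets of smaller rank (Steel, Van Wesep).
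\item (Coding Lemma) Let $\varphi:\bR\to\gamma$ be onto, with prewellordering $\leq_\varphi$. Every $Z\subseteq\bR^2$ has a subset, projective in $\leq_\varphi$, that meets each set $\varphi^{-1}\{\alpha\}\times\bR$ that $Z$ meets. Hence a surjection $\bR\to\wp(\gamma)$ is definable from $\varphi$ in $L(\leq_\varphi,\bR)$.
\item (Martin's Lemma, see \cite{MSS}) If a cofinal set of reals is a union of countably many pieces, then there are a piece $X$, a real $p$ and a function $k:\bR\to X$ recursive in $p$ such that $k(x)\equiv_T x\oplus p$ for all $x$.
\end{enumerate}

If $DC_\bR$ holds then every $L(B,\bR)$ with $B\subseteq\bR$ satisfies $DC$. Under $DC$, each function $\alpha$ from degrees to ordinals has a rank $[\alpha]$ in the ultrapower by the cone measure, and this ordinal determines $\alpha$ on a cone. We will often use the following consequence.\\

\noindent (G) If a set is defined from $a$ and $\alpha$, and the definition gives the same set for every $\alpha'$ that agrees with $\alpha$ on a cone, then the set is $OD_a$.\\

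A \emph{code} is a formula built from the atoms ``$v(n)=m$'' by negations and ordinal-indexed disjunctions. We let $\|c\|$ be the set of reals satisfying $c$, and call such sets \emph{$\infty$-Borel}. Satisfaction is absolute. Let $\bB_a$ be the collection of sets with a code in $\HOD_a$. It contains the arithmetical sets and is closed under complements and under preimages by Borel functions coded in $\HOD_a$. By taking least codes, it is also closed under unions of $OD_a$ subfamilies.

Let $Q_{a,d}$ be the Vop\v{e}nka poset of nonempty $OD_{a,d}$ subsets of $\sigma_d$, ordered by inclusion. We identify it with its canonical copy in $\HOD_{a,d}$. It is countable and has countably many $OD_{a,d}$ subsets. A filter is \emph{generic} if it meets all $OD_{a,d}$ dense sets. A generic $G$ determines a real $w_G$, where $w_G(n)=m$ iff $\{w\in\sigma_d:w(n)=m\}\in G$. Each $w\in\sigma_d$ is $w_G$ for the generic filter $G=\{q:w\in q\}$. Induction on codes gives:\\

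\noindent (V) If $P\in\bB_{a,d}$ and $G$ is generic, then $w_G\in P$ iff $P\cap\sigma_d\in G$.\\

\noindent We write $\exists^\bR P=\{y:\exists z\ (y\oplus z\in P)\}$.

\begin{lemma}[Woodin]\label{projection} Assume $DC$ and let $P$ be $OD_a$. Suppose that for every $d$ there is an $OD_{a,d}$ set $O\subseteq Q_{a,d}$ such that for all generic $G$, $w_G\in P$ iff $G\cap O\neq\emptyset$. Then $\exists^\bR P\in\bB_a$. In particular, $\bB_a$ is closed under $\exists^\bR$.
\end{lemma}
\begin{proof} Fix $d$. For $q\in Q_{a,d}$ let $X_{q,0}$ be the closure of $\exists^\bR q$, and for $\alpha>0$ let
\[X_{q,\alpha}=X_{q,0}\cap\bigcap_{\beta<\alpha}\ \bigcap_D\ \bigcup\{X_{q',\beta}:q'\subseteq q,\ q'\in D\},\]
where $D$ ranges over the $OD_{a,d}$ dense sets. All these sets are in $\bB_{a,d}$.

If $w_G=y\oplus z$ with $G$ generic, then $y\in X_{q,\alpha}$ for all $q\in G$, by induction on $\alpha$. Conversely, for fixed $y$ the sets $\{q:y\in X_{q,\alpha}\}$ decrease and stabilize below $\omega_1$. Below any member of the stable set we can meet all the dense sets while staying inside it, and the resulting $w_G$ has left half $y$. So $P_d=\bigcup_{q\in O}X_{q,\omega_1}$ is the set of left halves of those $w_G$ that lie in $P$. Therefore
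\[\exists^\bR(P\cap\sigma_d)\subseteq P_d\subseteq\exists^\bR P.\]
Let $c_d$ be the least code for $P_d$ in $\HOD_{a,d}$. Then $y\in\exists^\bR P$ iff $y\in\|c_d\|$ for a cone of $d$.

Every function $d\mapsto e_d$ into codes has a limit, defined by recursion on $[d\mapsto {\rm rank}(e_d)]$. If $e_d$ is an atom on a cone, it is constant on a cone and the limit is that atom. Limits commute with negation. If $e_d=\bigvee_{\beta<\gamma(d)}e_{d,\beta}$ on a cone, the limit is the disjunction of length $[\gamma]$ whose $[\beta]$th term is the limit of $d\mapsto e_{d,\beta(d)}$. By induction, $y$ satisfies the limit iff it satisfies $e_d$ on a cone. The limit of $d\mapsto c_d$ is thus an $OD_a$ code for $\exists^\bR P$.

The last assertion follows from (V), with $O=\{q:q\subseteq P\}$.
\end{proof}

\begin{lemma}[Woodin]\label{small} Assume $DC_\bR$. If $P$ is $\infty$-Borel, then it has a code that, in $L(P,\bR)$, is ordinal definable from $P$ and a real.
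\end{lemma}
\begin{proof} In $L(P,\bR)$ there is an $OD_P$ surjection from $\bR$ onto an infinite ordinal $\lambda$ that exceeds the length of every prewellordering Lipschitz reducible to $\bR\setminus P$. By the Coding Lemma it is enough to find a code for $P$ whose transitive closure injects into $\lambda$.

Let $c$ be a code for $P$. Call a set \emph{small} if it has a code in $\HOD_c$ whose transitive closure has size at most $|\lambda|$ there. If $P$ is small we are done. Otherwise $c$ has a subformula $\bigvee_{\alpha<\gamma}c_\alpha$ that defines a set which is not small, although each $\|c_\alpha\|$ is small. Then the $\alpha$ with $\|c_\alpha\|\not\subseteq\bigcup_{\beta<\alpha}\|c_\beta\|$ form a set of order type greater than $\lambda$. The first $\lambda$ of them give an $OD_c$ sequence $(X_\eta:\eta<\lambda)$ of disjoint nonempty small sets. So $\bigcup_{\zeta\leq\eta<\lambda}X_\zeta\times X_\eta$ is a small prewellordering of length $\lambda$. It is not reducible to $\bR\setminus P$, so $P$ is reducible to it. Substituting the reduction into its code gives the required code for $P$.
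\end{proof}

\section{Co-countable uniformization}

Here we prove the first implication of Theorem \ref{main}.

\begin{theorem}\label{cocountable} Co-countable uniformization implies that every relation on $\bR$ can be uniformized. It also implies clause 2 of Theorem \ref{main}.
\end{theorem}
\begin{proof} We begin with an argument in the style of the Posner--Robinson theorem.\footnote{Perfect sets are used for coding in a similar way in \cite{LS}.} Let $R\subseteq\bR^2$, and assume without loss that its domain is $\bR$. Write $w\rhd x$ if for every $v\leq_T x$ there is $u\leq_T w$ with $R(v,u)$. By countable choice, every $x$ has some $w\in2^\omega$ with $w\rhd x$. Set
\[Y_x=\{y:\text{there is no }x'\geq_T x\text{ such that }y\oplus x'\rhd x'\}.\]

Each $Y_x$ is countable. Otherwise it contains the branches of a perfect tree $p$. Let $x'=x\oplus p$ and $w\rhd x'$, and let $y$ be the branch of $p$ that follows $w$ at the splitting nodes. Then $y\oplus x'\geq_T w$, so $y\notin Y_x$, a contradiction.

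Take $F$ with $F(x)\notin Y_x$ for all $x$. Let $F^*(x)$ canonically code $x$ and the values $F(\{e\}^x)$, for those $e$ with $\{e\}^x$ total. For every $x$ there is $x'\geq_T x$ with $F(x)\oplus x'\rhd x'$, and hence with $F^*(x')\rhd x'$. By Martin's Lemma there is a function $k$ such that $k(x)\geq_T x$ and $F^*(k(x))\rhd k(x)$ for all $x$. We uniformize $R$ by sending $x$ to the real $u\leq_T F^*(k(x))$ of least index with $R(x,u)$.

Uniformization gives $DC_\bR$. Given $A$, a function that sends each $x$ to a real which is not $OD_{A,x}$ cannot be ordinal definable from $A$ and a real. It remains to show that every set is $\infty$-Borel, which is due to Woodin. Given $P_0$, let $P=\{y\oplus z:y\in P_0\}$.

Consider a countable Boolean algebra with distinguished elements $b_{n,m}$. If an ultrafilter $G$ contains exactly one $b_{n,m}$ for each $n$, define the real $w_G$ accordingly. Let $X$ be the set of ultrafilters $G$ with $w_G$ defined and in $P$. Let $O$ be the set of nonzero $q$ such that $X$ is comeager in the neighborhood of the Stone space given by $q$. By the Baire property there are dense sets $D_n$, $n<\omega$, such that
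\begin{equation}\label{baire}
\text{an ultrafilter meeting every $D_n$ is in $X$ iff it meets $O$.}
\end{equation}
By uniformization there is a function $K$ that assigns such a sequence to every real coding such an algebra with underlying set $\omega$.

Work in $L(P,K,\bR)$, which satisfies $DC$, and let $a=(P,K)$. Fix $d$ and consider the algebra $Q_{a,d}\cup\{\emptyset\}$ with $b_{n,m}=\{w\in\sigma_d:w(n)=m\}$. Its set $O$ is $OD_{a,d}$. Each bijection $h$ from $\omega$ onto the algebra gives a real coding it, and so, through $K$, dense sets $D^h_n$ satisfying \eqref{baire}. The bijections form a Polish space. For a finite injective sequence $s$ from the algebra, let
\[E_{s,n}=\{q:\{h\supseteq s:q\in D^h_n\}\text{ is nonmeager}\}.\]
This set is $OD_{a,d}$, and it is dense because the algebra is countable. If $G$ is generic, then for each $n$ the set $\{h:G\cap D_n^h\neq\emptyset\}$ is nonmeager in every neighborhood, hence comeager. So for some $h$, $G$ meets every $D^h_n$. Thus $w_G\in P$ iff $G$ meets $O$. By Lemma \ref{projection}, $P_0=\exists^\bR P$ is $\infty$-Borel.
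\end{proof}

\section{The cofinality of $\theta_A$}\label{cofinality}

In this section and the next, $A$ is as in Theorem \ref{local}. Let $B$ be a set that is not ordinal definable from $A$ and a real. By Wadge's lemma $A\in L(B,\bR)$. This model is definable from $w(B)$, so in it $B$ is still not ordinal definable from $A$ and a real. By Lemma \ref{small} it satisfies that all sets of reals are $\infty$-Borel. Since it is enough to find a tree for $A$ there, \emph{we assume $DC$ in both sections}.

Let $\Delta\neq\wp(\bR)$ be the collection of sets of reals that are $OD_{A,x}$ for some real $x$. Let $\theta=\theta_A$ be the supremum of the lengths of the prewellorderings in $\Delta$. As usual for the Solovay sequence, $P\in\Delta$ iff $w(P)<\theta$ (see \cite{Solovay,Larson}). We record four facts.

\begin{enumerate}
\item[(a)] Every map $\bR\to\theta$ that is ordinal definable from $A$ and a real is bounded.

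Indeed, let $0<\gamma<\theta$, and take the least $\beta$ such that for some $x$ the $\beta$th $OD_{A,x}$ set is a prewellordering of length $\gamma$. Sending $x\oplus y$ to the rank of $y$ in that prewellordering, or to $0$ when this makes no sense, gives an $OD_A$ surjection onto $\gamma$, uniformly in $\gamma$. A cofinal map would combine these into a surjection onto $\theta$.

\item[(b)] For each real $x$ there are at most $\theta$ many $OD_{A,x}$ sets of reals.

Those of a fixed Wadge rank are all reducible to one member of $\Delta$. So their canonical wellordering has the length of a prewellordering in $\Delta$.

\item[(c)] There is a real $x_0$ such that the Wadge ranks of the sets in $\bB_{A,x_0}$ are cofinal in $\theta$.

By Lemma \ref{small}, $\Delta=\bigcup_x\bB_{A,x}$. Now apply (a) to $x\mapsto\sup\{w(P):P\in\bB_{A,x}\}$.
\end{enumerate}

We set $a=(A,x_0)$, $\bB=\bB_a$, $H=\HOD_a$ and $H_x=\HOD_{a,x}$. By (c), each set in $\Delta$ is a continuous preimage of a set in $\bB$, and so has a code in $H[x]$ for some real $x$. We are free to replace $x_0$ by any real that computes it.

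\begin{enumerate}
\item[(d)] If $\varphi:\bR\to\gamma$ is onto and $\leq_\varphi$ is in $\bB_{a,x}$, then every fiber of $\varphi$ is in $\bB_{a,x}$.

This follows from Lemma \ref{projection} by induction, since $\varphi(y)\leq\alpha$ iff $\varphi(y')<\alpha$ for all $y'<_\varphi y$.
\end{enumerate}

The goal of the section is the next theorem. Under $AD^+$ it is a known consequence of the theory of scales, which is not available to us.

\begin{theorem}\label{cofomega} $\cf(\theta)=\omega$.
\end{theorem}

We need two lemmas. Let $J(P,x)=\{e:\{e\}^x\text{ is total and belongs to }P\}$. Let $y_{\alpha,x}$ be the $\alpha$th subset of $\omega$ in the canonical wellordering of $H_x$, or $\emptyset$ if there is none.

\begin{lemma}\label{limit} Let $P$ and $P^x$, for $x\in\bR$, be sets of reals. Suppose that for each real $v$, for a cone of $x$, $v\in P^x$ iff $v\in P$. If $J(P^x,x)\in H_x$ for cofinally many $x$, then $P\in\Delta$.
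\end{lemma}
\begin{proof} Let $\alpha(d)$ be the least $\alpha$ such that $J(P^x,x)=y_{\alpha,x}$ for some $x\in d$, or $0$ if there is none. Put $y_x=y_{\alpha(\deg x),x}$. Martin's Lemma, applied to the cofinal set $\{x:J(P^x,x)=y_x\}$, gives $k$ and $p$. Then $v\in P$ iff for a cone of $x$ there is $e\in y_{k(x)}$ with $\{e\}^{k(x)}=v$. By (G), $P$ is $OD_{a,p}$.
\end{proof}

\begin{lemma}\label{avoid} Suppose $Y\in\bB_{a,x}$ is nonempty and $r\subseteq\omega$ is not in $H_x$. Then there is $y\in Y$ with $r\notin H_x[y]$.
\end{lemma}
\begin{proof} If $r$ were in $\HOD_{a,x,d}$ for a cone of $d$, then (G), applied to its position in the wellordering of that model, would put $r$ in $H_x$. So we can fix $d$ with $Y\cap\sigma_d\neq\emptyset$ and $r\notin N=\HOD_{a,x,d}$. Take $G\subseteq Q_{(a,x),d}$ generic over $\HOD_{a,x,d,r}$ with $Y\cap\sigma_d\in G$. By (V), $w_G\in Y$. If $r=\tau^G$ for a name $\tau\in N$, then some condition forces $\tau=\check r$ over the larger model, and $r$ can be read off from that condition in $N$. Hence $r\notin N[G]\supseteq H_x[w_G]$.
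\end{proof}

\begin{proof}[Proof of Theorem \ref{cofomega}] All sets are $\infty$-Borel and $\Delta\neq\wp(\bR)$, so $\Delta$ is not closed under wellordered unions. Let $\rho$ be the least length of a sequence from $\Delta$ whose union $P$ is not in $\Delta$. Then $\rho$ is infinite and regular, and we may write $P$ as a disjoint union of nonempty sets $X_\zeta\in\Delta$, $\zeta<\rho$. For $\eta<\rho$ let
\[P_\eta=\bigcup_{\zeta<\eta}X_\zeta\qquad\text{and}\qquad \mathord{\leq_\eta}=\bigcup_{\zeta<\eta}X_\zeta\times(P_\eta\setminus P_\zeta).\]
Both are in $\Delta$ by the minimality of $\rho$. As $\leq_\eta$ is a prewellordering of length $\eta$, we get $\rho\leq\theta$.

If $\rho=\omega$, then the ranks $w(P_n)$ are cofinal in $\theta$. Otherwise one real would code reductions of all the $P_n$ to a single member of $\Delta$, and $P$ would be in $\Delta$. So we suppose $\rho>\omega$ and derive a contradiction.\\

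\noindent\textit{Claim 1.} $\rho=\theta$.\\

Suppose $\rho<\theta$, and let $\varphi:\bR\to\rho$ be an $OD_a$ surjection. Let $K_{\beta,z}$ be the $\beta$th $OD_{a,z}$ set of reals, and let $\beta(\eta)$ be least such that $P_\eta=K_{\beta(\eta),z}$ for some real $z$. By the Coding Lemma there is $Z\in\Delta$ that meets every $\varphi^{-1}\{\eta\}\times\bR$ and consists of pairs $(v,z)$ with $P_{\varphi(v)}=K_{\beta(\varphi(v)),z}$. If $Z$ is $OD_{a,x_1}$, then so is each $P_\eta$. Since $\cf(\rho)>\omega$, each $J(P,x)$ equals $J(P_\eta,x)$ for some $\eta$. So $J(P,x)\in H_x$ for all $x\geq_T x_1$. Lemma \ref{limit} now gives $P\in\Delta$, a contradiction. This proves Claim 1.\\

Thus $\theta$ is regular and $\Delta$ is closed under countable unions. The next claim is a simple form of Steel's construction of bounded norms \cite{SteelClosure}.\\

\noindent\textit{Claim 2.} There are $E\subseteq\bR$ and a surjection $\psi:E\to\theta$ that is bounded on the range of every continuous $h:\bR\to E$.\\

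Let $C$ have Wadge rank $\theta$. It is not selfdual, so a set is in $\Delta$ iff both it and its complement are reducible to $C$. Let
\[E=\{t\oplus t':f_t^{-1}[C]=\bR\setminus f_{t'}^{-1}[C]\},\qquad\psi(t\oplus t')=w(f_t^{-1}[C]).\]
Suppose $h(v)=h_0(v)\oplus h_1(v)$ is continuous with values in $E$. The set $\{v\oplus y:f_{h_0(v)}(y)\in C\}$ and its complement are both reducible to $C$. So it is in $\Delta$, and its rank bounds $\psi\circ h$. This proves Claim 2.\\

Set $\xi(x)=\sup\{\psi(z)+1:z\in E,\ z\leq_T x\}$. This function is degree invariant, monotone and cofinal in $\theta$, and its values are below $\theta$.\\

\noindent\textit{Claim 3.} For a cone of $x$, every nonempty $Y\in\bB_{a,x}$ contains a real $y$ with $\xi(x\oplus y)=\xi(x)$.\\

Consider the Solovay game in which I plays $z$ and II plays $v$. Player II wins iff $z\notin E$, or there is $\eta\geq\psi(z)$ such that $\leq_\eta$ has a code in $H[v]$. A winning strategy for I would give a continuous map into $E$. By Claim 2, $\psi$ would be bounded on its range by some $\eta$, and II could defeat it with any $v$ such that $\leq_\eta$ has a code in $H[v]$. So II has a winning strategy $s$.

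Let $r_x=J(P_{\xi(x)},x)$. By Lemma \ref{limit}, $r_x\notin H_x$ on a cone. Fix $x\geq_T s$ in this cone. By Lemma \ref{avoid} it is enough to show that $\xi(x\oplus y)>\xi(x)$ implies $r_x\in H_x[y]$.

So let $z\leq_T x\oplus y$ be in $E$ with $\psi(z)\geq\xi(x)$. The response of $s$ to $z$ is recursive in $x\oplus y$. Hence for some $\eta\geq\xi(x)$, $\leq_\eta$ has a code in $H_x[y]$. The prewellordering $\{(e,e'):\{e\}^x\leq_\eta\{e'\}^x\}$ therefore belongs to $H_x[y]$, and so does each of its initial segments. One of these is $r_x$. This proves Claim 3.\\

Let $\nu$ be the set of $Z\subseteq\theta$ such that $\xi(x)\in Z$ for a cone of $x$. It is a nonprincipal ultrafilter, and it is ordinal definable by (G).\\

\noindent\textit{Claim 4.} $\nu$ is $\theta$-complete.\\

Let $g:\theta\to\gamma$ with $\gamma<\theta$, and put $g^*(x)=g(\xi(x))$. We show that $g^*$ is constant on a cone. Fix a surjection $\varphi:\bR\to\gamma$ and a real $x_1$ with $\leq_\varphi$ in $\bB_{a,x_1}$. By (d) and Claim 3, for a cone of $x$ there is $y$ with $\varphi(y)=g^*(x)=g^*(x\oplus y)$. So for cofinally many $x$ there is $e$ with $g^*(x)=\varphi(\{e\}^x)$. Martin's Lemma then gives a real $p$ and a total function $k'$ recursive in $p$ such that $g^*(x)=\varphi(k'(x))$ for all $x\geq_T p$.

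Now fix $x\geq_T p\oplus x_1$ in the cone of Claim 3. The set
\[\{y:g^*(x\oplus y)\neq g^*(x)\}=\{y:\varphi(k'(x\oplus y))\neq\varphi(k'(x))\}\]
is in $\bB_{a,x}$. By Claim 3 it is empty. This proves Claim 4.\\

We finish by working in $H$, where $\theta$ is now measurable. Identify $\bB$ with its canonical copy in $H$. There it is a complete Boolean algebra, and each element is the Boolean value of a code, computed from the countably many elements that correspond to the atoms $v(n)=m$. It has the $\theta$-chain condition by (a). It has size at least $\theta$ by (c) and the regularity of $\theta$.

Let $i:H\to H'$ be the ultrapower by $\nu\cap H$. We check by induction that the value in $i(\bB)$ of any code in $H'$ belongs to $i[\bB]$. Atoms and negations are clear. Suppose the terms of a disjunction have values $i(b_\alpha)$. The sequence of the $b_\alpha$ is in $H$. Its supremum $b$ is the supremum of fewer than $\theta$ of its terms. So $i(b)$ is the supremum of the $i(b_\alpha)$, as required. By elementarity every element of $i(\bB)$ is the value of a code in $H'$, and hence $i(\bB)=i[\bB]$. This is impossible for a set of size at least $\theta$.
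\end{proof}

\section{Trees on $\theta_A$}\label{trees}

We keep the assumptions and notation of Section \ref{cofinality}, and prove the Suslin part of Theorem \ref{local}.

\begin{theorem}\label{suslin} $A$ is the projection of a tree on $\omega\times\theta$.
\end{theorem}

Fix an increasing sequence of nonzero ordinals $\lambda_n$ cofinal in $\theta$, and $OD_A$ surjections $\varphi_n:\bR\to\lambda_n$ and $\pi_n:\bR\to\wp(\lambda_n)$. By countable choice we can increase $x_0$ so that $\bB$ contains $A$, each $\leq_{\varphi_n}$, and each set $\{y\oplus v:\varphi_n(v)\in\pi_n(y)\}$. By (d) and Lemma \ref{projection}, $\{y:\alpha\in\pi_n(y)\}\in\bB$ for all $\alpha<\lambda_n$.

We code trees on $\theta$ as follows. View a real $y$ as a sequence of reals $(y)_n$. Put $\alpha\in Z_y$ iff $\alpha\in\pi_n((y)_n)$, where $n$ is least with $\alpha<\lambda_n$. Every subset of $\theta$ is of the form $Z_y$. Using a bijection between $\theta^{<\omega}$ and $\theta$, let $T_y$ be the set of $u\in\theta^{<\omega}$ all of whose nonempty initial segments have their index in $Z_y$. Then every nonempty tree on $\theta$ is some $T_y$, and
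\[\{y:u\in T_y\}\in\bB\quad\text{for every }u\in\theta^{<\omega}.\]
Let $WF=\{y:T_y\text{ is wellfounded}\}$.

Let $\Sigma$ be the class of sets $\exists^\bR\bigcap_{n<\omega}C_n$ with every $C_n\in\bB$. The sequence $(C_n:n<\omega)$ need not be $OD_a$. Every singleton $\{t\}$ is a countable intersection of basic open sets, and the relation $v=f_t(y)$ is arithmetical. Hence $\Sigma$ is closed under Lipschitz preimages.

We will show that $WF\notin\Sigma$, using the following bound of Kunen--Martin type.

\begin{lemma}\label{bound} Let $(D_u:u\in\theta^{<\omega})$ be any family of members of $\bB$ such that, for every real $v$, $U_v=\{u:v\in D_u\}$ is a wellfounded tree. Then the ranks of the trees $U_v$ are bounded below $\theta^+$.
\end{lemma}
\begin{proof} Fix a degree $d$. A \emph{position} is a pair $(q,u)$ with $q\in Q_{a,d}$ and $q\subseteq D_u$. A \emph{successor} of $(q,u)$ is a position $(q',u')$ such that $q'\subseteq q$ and $u'$ is an immediate extension of $u$. Let $R_\alpha$ be the set of positions that have, for every $\beta<\alpha$ and every $OD_{a,d}$ dense open $D\subseteq Q_{a,d}$, a successor $(q',u')\in R_\beta$ with $q'\in D$.

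The sets $R_\alpha$ decrease, and so stabilize. If the stable set were nonempty, we could build in it a sequence of successive positions $(q_n,u_n)$ such that the $q_n$ generate a generic filter $G$. By (V), $w_G$ would be in every $D_{u_n}$, and $U_{w_G}$ would be illfounded. So each position leaves the sequence. Let $o_d(q,u)$ be the least $\alpha$ with $(q,u)\notin R_\alpha$. For each position there is then an $OD_{a,d}$ dense open $D$ such that
\begin{equation}\label{drop}
o_d(q',u')<o_d(q,u)\text{ for every successor }(q',u')\text{ with }q'\in D.
\end{equation}

For $v\in\sigma_d$ and $u\in U_v$ let
\[o_{d,v}(u)=\min\{o_d(q,u):(q,u)\text{ is a position and }v\in q\}.\]
This is defined, since $q=D_u\cap\sigma_d$ qualifies. Suppose $u'\in U_v$ is an immediate extension of $u$. Take $q$ attaining the minimum, $D$ as in \eqref{drop}, and $q''\in D$ with $v\in q''$. Then $q'=q\cap q''\cap D_{u'}$ shows that $o_{d,v}(u')<o_{d,v}(u)$. Therefore
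\[o_v(u)=[d\mapsto o_{d,v}(u)]\]
decreases strictly along $U_v$.

It remains to see that the set $\Omega=\{o_v(u):v\in\bR,\ u\in U_v\}$ has size at most $\theta$, for then its order type is the required bound. Given $v$ and $u$, let $q_d$ be the first $OD_{a,d}$ set attaining the minimum in $o_{d,v}(u)$, and let
\[b=\{v':v'\in q_d\text{ for a cone of }d\}.\]
By (G), applied to the position of $q_d$ among the $OD_{a,d}$ sets, $b$ is $OD_a$. Also $v\in b\subseteq D_u$, and $o_{v'}(u)\leq o_v(u)$ for every $v'\in b$. So $o_v(u)=\max\{o_{v'}(u):v'\in b\}$ is determined by the pair $(b,u)$. By (b) there are at most $\theta$ such pairs.
\end{proof}

\begin{lemma}\label{notsigma} $WF\notin\Sigma$.
\end{lemma}
\begin{proof} Suppose $WF=\exists^\bR\bigcap_nC_n$ with $C_n\in\bB$. Let
\[D_u=\{y\oplus z:u\in T_y\text{ and }y\oplus z\in C_n\text{ for all }n<|u|\}.\]
If $y\oplus z$ is in every $C_n$, then $U_{y\oplus z}=T_y$ and $y\in WF$. Otherwise $U_{y\oplus z}$ has finite height. So all these trees are wellfounded, and every nonempty wellfounded tree on $\theta$ is among them. Their ranks are unbounded in $\theta^+$, contrary to Lemma \ref{bound}.
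\end{proof}

The last lemma shows that any set outside $\Delta$ can be used to enumerate the reals of $H_x$. The game is a variant of Steel's comparison of jump operators \cite{SteelJump}.

\begin{lemma}\label{enumerate} If $B\notin\Delta$, then for a cone of $x$ every subset of $\omega$ in $H_x$ is recursive in $J(B,x)$.
\end{lemma}
\begin{proof} Suppose not. Let $\alpha(d)$ be the least $\alpha$ such that $y_{\alpha,x}\not\leq_T J(B,x)$ for some $x\in d$, or $0$ if there is none. Put $y_x=y_{\alpha(\deg x),x}$. Then $y_x\not\leq_T J(B,x)$ for cofinally many $x$.

Let I play $z\oplus v$ and let II play $\langle n\rangle\cat x$. Player II wins iff
\[v\leq_T x\quad\text{and}\quad(z\in B\iff n\in y_x).\]
Suppose $s$ is a winning strategy for II. Then $z\in B$ iff, for a cone of $v$, the response $\langle n\rangle\cat x$ of $s$ to $z\oplus v$ has $n\in y_x$. These responses satisfy $x\geq_T v$, so (G) applies and $B$ is $OD_{a,s}$. This is a contradiction.

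So I has a winning strategy $s$. Let $x\geq_T s$, and let $z_n\oplus v_n$ be the response of $s$ to $\langle n\rangle\cat x$. These reals are recursive in $x$, uniformly in $n$. Since I wins, $n\in y_x$ iff $z_n\notin B$. Thus $y_x\leq_T J(B,x)$ for all $x\geq_T s$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{suslin}] By (c), take $B_n\in\bB$ with $w(B_n)\geq\lambda_n$. The set $B=\{\langle n\rangle\cat y:y\in B_n\}$ is not in $\Delta$. The relation $r=J(B,x)$ is a countable intersection of members of $\bB$. Indeed, it says that for all $e$ and $n$: if $\{e\}^x$ is not total then $e\notin r$, and if $\{e\}^x=\langle n\rangle\cat y$ then $e\in r\iff y\in B_n$.

For $r\subseteq\omega$ let $W^r_e$ be the $e$th subset of $\omega^{<\omega}$ that is recursively enumerable in $r$. Define $t_s\in\omega^{<\omega}$ for $s\in\omega^{<\omega}$ by recursion. Let $t_\emptyset=\emptyset$. Let $t_{s\cat m}$ be the first extension of $t_s\cat m$ in $W^r_{|s|}$ if there is one, and $t_s\cat m$ otherwise. Put $k_r(v)=\bigcup_nt_{v\rest n}$. Then $k_r$ is a continuous injection, each of its values meets every dense set recursive in $r$, and $(r,v)\mapsto k_r(v)$ is arithmetical. It follows that
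\[A'=\{x\oplus k_{J(B,x)}(v):x\in\bR,\ v\in A\}\]
is in $\Sigma$.

By Lemma \ref{notsigma}, $WF$ is not Lipschitz reducible to $A'$. So Wadge's lemma gives $t$ with $A'=f_t^{-1}[\bR\setminus WF]$. Fix $x\geq_T t$ in the cone of Lemma \ref{enumerate}, and let $k=k_{J(B,x)}$. Every value of $k$ is Cohen generic over $H_x$.

For $u\in\theta^{<\omega}$, the set $\{g:u\in T_{f_t(x\oplus g)}\}$ has a code in $H_x$. Whether a real that is Cohen generic over $H_x$ satisfies this code is decided by a finite initial segment of it. Hence
\[O_u=\{v:u\in T_{f_t(x\oplus k(v))}\}\]
is clopen. The sets $O_u$ shrink as $u$ is extended. Since $k$ is injective,
\[v\in A\iff x\oplus k(v)\in A'\iff\exists h\in\theta^\omega\ \forall n\ (v\in O_{h\rest n}).\]
Let $T$ be the tree of pairs $(s,u)$ with $|s|=|u|$ such that some member of $O_u$ extends $s$. A pair $(v,h)$ is a branch of $T$ iff $v$ is in the closure of every $O_{h\rest n}$, that is, iff $v$ is in every $O_{h\rest n}$. So $A=p[T]$.
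\end{proof}

\section{All sets are $\Theta$-uB}

We now drop the assumption of $DC$. A \emph{normal fine measure} on $\wp_{\omega_1}(\bR)$ is a countably complete ultrafilter $\mu$ with two properties. Each real belongs to almost every $\sigma$. If $\emptyset\neq f(\sigma)\subseteq\sigma$ for almost every $\sigma$, then some real belongs to $f(\sigma)$ for almost every $\sigma$. Without $DC$ we do not know in advance that the ultrapower by $\mu$ is wellfounded, so we take it one Wadge level at a time.

\begin{lemma}\label{ub} Assume $DC_\bR$ and let $\mu$ be a normal fine measure on $\wp_{\omega_1}(\bR)$. If $A$ and $\bR\setminus A$ are Suslin, then $A$ is $\Theta$-uB, as witnessed by trees on $\omega\times\Theta$.
\end{lemma}
\begin{proof} Let $A=p[T]=\bR\setminus p[S]$. By keeping only the ordinals on leftmost branches, we may assume that both trees are on $\omega\times\kappa$ with $\kappa<\Theta$.

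For a real $x$ let $\sigma^x=\{(x)_n:n<\omega\}$. For $\xi<\Theta$ let $\mathcal F_\xi$ be the set of functions $f:\wp_{\omega_1}(\bR)\setminus\{\emptyset\}\to\kappa$ such that $\{x\oplus y:f(\sigma^x)\leq f(\sigma^y)\}$ has Wadge rank at most $\xi$. Such an $f$ is determined by this prewellordering and its range. So by the Coding Lemma $\mathcal F_\xi$ is a surjective image of $\bR$, and by $DC_\bR$ the order $\mathcal F_\xi/\mu$ is a wellorder of length less than $\Theta$. Let $[f]_\xi$ be the rank of $f$ in it. Any family of functions into $\kappa$ that is indexed by reals lies in a single $\mathcal F_\xi$.

Let $T^*$ consist of the pairs $(s,\langle(\xi,[f_i]_\xi):i<|s|\rangle)$ such that $\xi<\Theta$, each $f_i\in\mathcal F_\xi$, and $(s,\langle f_i(\sigma):i<|s|\rangle)\in T$ for almost every $\sigma$. Define $S^*$ from $S$ in the same way, and identify $\Theta\times\Theta$ with $\Theta$. Constant functions show that $p[T]\subseteq p[T^*]$. Countable choice and countable completeness give the reverse inclusion. Likewise $p[S^*]=p[S]$. By absoluteness of wellfoundedness, $p[T^*]$ and $p[S^*]$ are disjoint in all generic extensions.

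Let $\bP$ be a surjective image of $\bR$. We may take it to be a preorder on a set of reals. Let $\dot x$ be a name for a real, and let $N=\{(q,s):q\Vdash\check s\subseteq\dot x\}$. By normality, for almost every $\sigma$ and all $n$, the conditions that decide $\dot x\rest n$ are dense in $\bP\cap\sigma$. For such $\sigma$, let $M_\sigma$ be the least inner model of $ZF$ containing $T$, $S$, $\sigma$ and the restrictions of $\bP$ and $N$ to $\sigma$. The restriction of $N$ gives a $\bP\cap\sigma$-name $\dot x_\sigma\in M_\sigma$ for a real.

Since $M_\sigma\subseteq L[T,S,z]$ for some real $z$, it has only countably many subsets of $\sigma$. So every condition in $\bP\cap\sigma$ belongs to an $M_\sigma$-generic filter in $V$. By absoluteness, it is forced over $M_\sigma$ that $\dot x_\sigma$ is in exactly one of $p[T]$ and $p[S]$. Let $\dot\ell_\sigma$ name the leftmost branch witnessing this.

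Let $D_n$ be the set of $q\in\bP$ that decide $\dot x\rest n$ and, for almost every $\sigma$, decide over $M_\sigma$ both $\dot\ell_\sigma\rest n$ and which tree is used. By normality $D_n$ is dense. Let $f_{q,i}(\sigma)$ be the value that $q$ forces for $\dot\ell_\sigma(i)$, or $0$ if there is none. Fix $\xi$ with all $f_{q,i}$ in $\mathcal F_\xi$.

Let $G\subseteq\bP$ be $V$-generic. Any two conditions in $G$ have a common extension, and it lies in almost every $\sigma$. So all conditions in $G\cap\bigcup_nD_n$ select the same tree almost everywhere. Also, for $i<n$ and $q\in G\cap D_n$, the ordinal $\alpha_i=[f_{q,i}]_\xi$ does not depend on $n$ or $q$. Thus $\langle(\xi,\alpha_i):i<\omega\rangle$ witnesses that $\dot x^G$ is in $p[T^*]$ or in $p[S^*]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}] The hypothesis holds for both $A$ and its complement. Both are Suslin by Theorem \ref{suslin}, and Lemma \ref{ub} gives the last assertion.
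\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] We quote two results. Martin and Woodin showed that $ZF+AD+$``every set of reals is Suslin'' implies $AD_\bR$ (see \cite[Section 9]{DMT} and \cite{Larson}). Solovay \cite{Solovay} showed that $ZF+AD_\bR$ implies that there is a normal fine measure on $\wp_{\omega_1}(\bR)$.

Clause 1 implies clause 2 by Theorem \ref{cocountable}, clause 2 implies clause 3 by Theorem \ref{local}, and clause 3 implies clause 4 by the Martin--Woodin theorem. Clause 4 implies clause 1, by the game in which I plays $x$ and II must answer with a real outside $Y_x$. So the first four clauses are equivalent. Together they imply clause 5, by Solovay's theorem and Lemma \ref{ub}. Clause 5 implies clause 3 by definition.
\end{proof}

We close with an application and a limitation. Recall that $AD^+$ is the conjunction of $DC_\bR$, ``all sets of reals are $\infty$-Borel'', and ordinal determinacy. The last says that the game on $\lambda$ with payoff $\pi^{-1}[A]$ is determined whenever $\lambda<\Theta$, $\pi:\lambda^\omega\to\bR$ is continuous and $A\subseteq\bR$.

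\begin{corollary}\label{adplus} Over $ZF$, $AD_\bR$ is equivalent to $AD$ plus uniformization, and it implies $AD^+$.
\end{corollary}
\begin{proof} Given Theorem \ref{main}, only ordinal determinacy needs proof. Under $AD+DC$ it holds whenever $A$ and its complement are Suslin \cite{KKMW}. Apply this in a model $L(B,\bR)$ that contains trees for $A$ and its complement and a prewellordering of length $\lambda$. By the Coding Lemma this model contains $\pi$ and $\lambda^\omega$, so the strategy is winning in $V$.
\end{proof}

It is known that no model of the form $L(\wp(\bR))$ satisfies $AD^+$ together with full universal Baireness of all sets (see \cite{Muller}). The argument of Feng, Magidor and Woodin \cite{FMW} for sharps shows that the failure occurs at the first collapse not covered by Theorem \ref{main}. We include it for completeness. Note that $AD_\bR$ passes from $V$ to $L(\wp(\bR))$.

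\begin{proposition}\label{sharp} Assume $AD_\bR$ and $V=L(\wp(\bR))$. Let $A=\{\langle n\rangle\cat x:n\in x^\#\}$. There are no trees $T,S$ with $p[T]=A$ that project to complements after forcing with $Coll(\omega,\Theta)$.
\end{proposition}
\begin{proof} By Corollary \ref{adplus}, $AD^+$ holds. Woodin showed that $AD^++V=L(\wp(\bR))$ implies $\HOD=L[Z]$ for some $Z\subseteq\Theta$ (see \cite[Section 2]{IT}).

Suppose $T,S$ are as described and $G\subseteq Coll(\omega,\Theta)$ is generic. Consider the tree on ordinals that searches for the following objects:
\begin{enumerate}
\item a real $x$ and a set $y\subseteq\omega$;
\item for each $n$, a witness that $\langle n\rangle\cat x$ is in $p[T]$ if $n\in y$, and in $p[S]$ if $n\notin y$;
\item a branch of the Shoenfield tree on $\Theta^+$ witnessing the $\Sigma^1_2$ statement ``$y$ is not the sharp of $x$''.
\end{enumerate}
This tree is wellfounded in $V$, and hence in $V[G]$. So in $V[G]$ every real $x$ has a sharp, namely $\{n:\langle n\rangle\cat x\in p[T]\}$. As $Z$ is coded by a real there, $Z^\#$ exists in $V[G]$. By the homogeneity of the collapse, $Z^\#\in\HOD^V=L[Z]$, which is impossible.
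\end{proof}

\begin{thebibliography}{99}
\bibitem{AMR} A. Andretta and L. Motto Ros, \emph{Souslin quasi-orders and bi-embeddability of uncountable structures}, arXiv:1609.09292.
\bibitem{Becker} H. Becker, \emph{A property equivalent to the existence of scales}, Trans. Amer. Math. Soc. 287 (1985), 591--612.
\bibitem{FMW} Q. Feng, M. Magidor and W. H. Woodin, \emph{Universally Baire sets of reals}, in Set Theory of the Continuum, Springer, 1992, 203--242.
\bibitem{HK} L. A. Harrington and A. S. Kechris, \emph{On the determinacy of games on ordinals}, Ann. Math. Logic 20 (1981), 109--154.
\bibitem{IT} D. Ikegami and N. Trang, \emph{Preservation of AD via forcings}, arXiv:2304.00449.
\bibitem{Jackson} S. Jackson, \emph{Structural consequences of AD}, in Handbook of Set Theory, Springer, 2010.
\bibitem{KKMW} A. S. Kechris, E. M. Kleinberg, Y. N. Moschovakis and W. H. Woodin, \emph{The axiom of determinacy, strong partition properties and nonsingular measures}, in Cabal Seminar 77--79, Lecture Notes in Math. 839, Springer, 1981.
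\bibitem{Larson} P. B. Larson, \emph{Extensions of the Axiom of Determinacy}, University Lecture Series 78, Amer. Math. Soc., 2023.
\bibitem{LSW} P. B. Larson, G. Sargsyan and T. Wilson, \emph{A model of the Axiom of Determinacy in which every set of reals is universally Baire}, Forum Math. Sigma 13 (2025), e94.
\bibitem{LS} P. Lutz and B. Siskind, \emph{Part 1 of Martin's Conjecture for order-preserving and measure-preserving functions}, arXiv:2305.19646.
\bibitem{MSS} A. Marks, T. A. Slaman and J. R. Steel, \emph{Martin's conjecture, arithmetic equivalence, and countable Borel equivalence relations}, in The Cabal Seminar, Volume III, Cambridge University Press, 2016.
\bibitem{Muller} S. M\"uller, \emph{Determinacy and large cardinals}, arXiv:2302.02248.
\bibitem{DIMT} G. Sargsyan, \emph{Descriptive inner model theory}, Bull. Symb. Logic 19 (2013), 1--55.
\bibitem{Sar} G. Sargsyan, \emph{$AD_\bR$ implies that all sets of reals are $\Theta$ universally Baire}, arXiv, October 2021.
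\bibitem{Solovay} R. M. Solovay, \emph{The independence of DC from AD}, in Cabal Seminar 76--77, Lecture Notes in Math. 689, Springer, 1978.
\bibitem{SteelClosure} J. R. Steel, \emph{Closure properties of pointclasses}, in Cabal Seminar 77--79, Lecture Notes in Math. 839, Springer, 1981.
\bibitem{SteelJump} J. R. Steel, \emph{A classification of jump operators}, J. Symb. Logic 47 (1982), 347--358.
\bibitem{DMT} J. R. Steel, \emph{The derived model theorem}, in Logic Colloquium 2006, Cambridge University Press, 2009.
\end{thebibliography}

\end{document}
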